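\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\ep}{\varepsilon}
\newcommand{\K}{\mathcal{K}}

\begin{document}

\title[Classification of compact ancient solutions]{Classification of compact ancient solutions to three-dimensional Ricci flow without a noncollapsing assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all ancient solutions to the Ricci flow on $S^3$, assuming neither noncollapsing nor symmetry. Besides the shrinking spheres and Perelman's solution there are exactly three families. Up to scaling and translation in time, these are a one-parameter family of Type I solutions, a two-parameter family asymptotic to a flat $\R\times T^2$, and an infinite-dimensional family indexed by measures on the circle.
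\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A Ricci flow is ancient if it is defined on an interval $(-\infty,T)$. In this paper we give the complete list of ancient solutions on $S^3$, and hence, up to coverings, on all closed three-manifolds.

In dimension two, Daskalopoulos, Hamilton, and \v Se\v sum \cite{DHS} showed that an ancient solution on $S^2$ is round or is the King--Rosenau solution. Their theorem needs no further hypothesis. In dimension three, the known classification concerns $\kappa$-noncollapsed solutions. Brendle \cite{Br} settled the noncompact case, and the compact case is the following theorem.

\begin{theorem}[Brendle, Daskalopoulos, \v Se\v sum \cite{BDS}]\label{BDS}
A $\kappa$-noncollapsed ancient solution on $S^3$ is a family of shrinking round spheres or Perelman's solution.
\end{theorem}

For noncollapsed flows in higher dimensions, see \cite{BDNS,BL}. Theorem \ref{BDS} fails without noncollapsing. The collapsed examples on $S^3$ known to us are the ancient Berger spheres, Fateev's solutions \cite{Fa,BKN}, and the $O(2)\times O(2)$-invariant solution of Bourni, Buttsworth, Lafuente, and Langford \cite{BBLL}. Lai's flying wings \cite{Lai} are noncompact relatives of the last one.

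To state our results, let $D(t)$ be the diameter of $g(t)$, and let
\[r(p,t)=\sup\{\rho: R(\cdot,t)\le\rho^{-2}\text{ on }B_t(p,\rho)\}\]
be the curvature radius. We write $\partial_1,\partial_2$ for the generators of the standard action of $T^2$ on $S^3\subset\mathbb C^2$, and call their zero sets the cores.

\begin{definition}
Let $\Omega=\R^k\times T^{3-k}$, $k\in\{1,2\}$, carry a flat product metric $g_\infty$. An ancient solution on $S^3$ has \emph{flat limit} $\Omega$ if $\Omega$ can be identified with an open subset of $S^3$ (the \emph{chart}) so that $g(t)\to g_\infty$ on $\Omega$ as $t\to-\infty$, and $\liminf_{t\to-\infty}r(o,t)/|t|>0$ at the origin $o\in\Omega$.
\end{definition}

\begin{theorem}\label{structure}
Every ancient solution on $S^3$ has one of the following properties.
\begin{itemize}
\item[(A)] It is $\kappa$-noncollapsed for some $\kappa>0$.
\item[(B)] Along some sequence $t_i\to-\infty$, $D^2R_{\max}$ is bounded and $D^{-3}\mathrm{vol}\to0$.
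\item[(C)] It has flat limit $\R\times T^2$.
\item[(D)] It has flat limit $\R^2\times S^1$.
\end{itemize}
\end{theorem}

We then classify the solutions in each collapsed case.

\begin{theorem}\label{typeI}
For each $Z=a\partial_1+b\partial_2$ with $a,b>0$ there is a $T^2$-invariant Type I ancient solution $g_Z$ with $|Z|\to1$ uniformly as $t\to-\infty$. Every solution with property (B) is isometric to a time translate of some $g_Z$, and the pair $\{a,b\}$ is unique.
\end{theorem}

\begin{theorem}\label{torus}
For each invariant flat metric $G$ on $T^2$ there is a $T^2$-invariant ancient solution $g_G$ with flat limit $dx^2+G$ on the complement of the cores. Every solution with property (C) is isometric to a time translate of some $g_G$, and $G$ is unique up to signed permutations of $\partial_1,\partial_2$.
\end{theorem}

In case (D) we rescale so that $g_\infty=dx^2+d\theta^2$, with $x\in\R^2$ and $\theta\in\R/2\pi\mathbb Z$. Such a solution, together with its chart, is called a \emph{pancake}. Two pancakes are identified if they differ by an isometry which respects the charts.

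\begin{theorem}\label{pancake}
Every pancake is a warped product $\bar g+\varphi^2d\theta^2$ over a disk. There is a unique finite positive measure $\mu$ on the unit circle such that
\[U(x):=\int e^{x\cdot\xi}\,d\mu(\xi)=\lim_{t\to-\infty}\frac{e^{-2t-b}}{\pi}\int_{\{\varphi(\cdot,t)\le\tanh b\}}K_0(|x-y|)\,dy,\]
where $b=|t|^{1/100}$ and $K_0$ is the modified Bessel function. This defines a bijection between pancakes and finite positive measures whose support lies in no closed half-circle.
\end{theorem}

At time $t$, the nearly flat part of the pancake $g_\mu$ lies over the convex region $\{U\le e^{-2t}\}$, up to a bounded error. Changes of chart and translations in time act by $\mu\mapsto e^{s+v\cdot\xi}A_*\mu$, with $s\in\R$, $v\in\R^2$, $A\in O(2)$. Together, Theorems \ref{BDS}--\ref{pancake} give our main result.

\begin{theorem}\label{main}
Up to diffeomorphisms, translations in time, and parabolic rescalings, the ancient solutions to the Ricci flow on $S^3$ are the shrinking round spheres, Perelman's solution, and the solutions $g_Z$, $g_G$, and $g_\mu$.
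\end{theorem}

By \cite{Chen,Ha86,DHS}, the universal cover of any other compact three-dimensional ancient solution is one of these, is flat, or is the product of $\R$ with a round sphere or the King--Rosenau solution. The Berger spheres are the $g_Z$ with $a=b$, Fateev's solutions are among the $g_G$, and the solution of \cite{BBLL} corresponds to the uniform measure.

In mean curvature flow, collapsed convex ancient solutions were studied in \cite{Wang,BLT1}. The solutions emerging from polytopes in \cite{BLT2} are analogous to pancakes with finitely supported $\mu$. Entire solutions indexed by measures appear in the work of Hamel and Nadirashvili \cite{HN} on the KPP equation.

The paper is organized as follows. Section \ref{s2} proves Theorem \ref{structure}. Curvature bounds come from local covers, as in \cite{Bam}. The main point is that a loop of length $L$ which is contractible nearby forces the high curvature region to recede, backward in time, at speed at least $c/L$. Section \ref{s3} proves Theorem \ref{typeI} by a stability argument, and Section \ref{s4} contains estimates for solutions with a flat limit.

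Section \ref{s5} provides a substitute for the avoidance principle, and uses it to prove Theorem \ref{torus}. It rests on the preservation of Lipschitz bounds under the harmonic map heat flow, which is due to Lee and Tam \cite{LT} and Lee and Wan \cite{LW}; see also \cite{FLS}. We run the target flow slightly faster, so that an excess in the Lipschitz constant is traded for a shift in time. In Section \ref{s6} we minimize this shift, in the spirit of the sliding method \cite{BN}, and deduce that pancakes are warped products.

Section \ref{s7} shows that $z=\operatorname{artanh}\varphi$ satisfies an inequality of Modica type \cite{Mo}, with almost equality where it matters. This yields an almost conserved integral, from which Section \ref{s8} obtains the measure and the uniqueness statement. Section \ref{s9} constructs a pancake for each measure.

\section{Structure of compact ancient solutions and proof of Theorem \ref{structure}}\label{s2}

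Throughout, $M=S^3$ and $\Box=\partial_t-\Delta$. Tensors are differentiated in time in evolving orthonormal frames. An ancient solution on $M$ has positive sectional curvature \cite{Chen,Ha86} and satisfies $\partial_tR\ge0$ \cite{Ha93}. Hence $r$ is $1$-Lipschitz in $p$ and nonincreasing in $t$, we have $D(t)\le C|t|$ for $-t$ large, and Shi's estimates apply wherever the curvature is bounded. Since $M$ is not almost flat, $r\le CD$.

We use two results of Perelman. The inequality $|\nabla\ell|^2+R\le C\ell/\tau$ for the reduced distance \cite[7.2]{P02}, together with $\ell(p,\tau)\le\tau R(p,t)$, gives
\begin{equation}\label{harnack}
R(q,t-\tau)^{1/2}\le CR(p,t)^{1/2}+C\tau^{-1}d_{t-\tau}(p,q).
\end{equation}
The second result is \cite[11.6]{P02}:
\begin{itemize}
\item[(P)] Consider a possibly incomplete flow with nonnegative curvature operator on $[t-\rho^2,t]$. If $B_t(p,\rho)$ is relatively compact and has volume at least $w\rho^3$, then $R\le C(w)\rho^{-2}$ on $B_t(p,\rho/4)$.
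\end{itemize}

A \emph{sequence of slices} is a sequence $(M_i,p_i)$ of pointed time slices of ancient solutions on $M$, viewed at scales $\lambda_i\le CD$. We pass to subsequences freely, so that it converges to an Alexandrov space $Y$. We recall the following facts from \cite{Ya,SY1} and \cite[Section 3]{SY2}, and, for (C3), from \cite{Fu,CFG}.
\begin{itemize}
\item[(C1)] If $\dim Y=2$, then over compact parts of $Y$ there is a local circle action on $M_i$ with short orbits and orbit space $Y$. Its fixed points lie exactly over $\partial Y$. A solid torus lies over a small disk around each interior point.
\item[(C2)] If $\dim Y=1$, then $M_i$ fibers over compact parts of the interior, with small spheres or tori as fibers. In the second case we call $Y$ a \emph{tube}. As $M$ contains no Klein bottle, a solid torus lies over a neighborhood of each endpoint of a tube.
\item[(C3)] Where the curvature is bounded, $M_i$ is $o(1)$-close in every $C^m$ to a metric invariant under a local action of $S^1$ (if $\dim Y=2$) or $T^2$ (if $\dim Y=1$). The action has no fixed points, and its orbits are the fibers. Away from the endpoints of a tube, the orbits have bounded second fundamental form.
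\item[(C4)] By Toponogov's theorem, $\dim Y$ does not increase if the scales are increased. If the limits are one-dimensional at all scales between $\lambda_i$ and $\lambda_i'$, the intermediate annuli are products, so the type of fiber is the same at both scales.
\end{itemize}

\begin{lemma}\label{interior}
Suppose that $\dim Y=3$, or that $p_i$ converges to an interior point of a surface or of a tube. Then $\liminf r(p_i)>0$.
\end{lemma}

\begin{proof}
Let $n=3-\dim Y$. There are $\delta>0$ and open sets $N_i\supset B(p_i,100\delta)$ with $\pi_1(N_i)=\mathbb Z^n$, such that loops of length $o(1)$ at any point of $B(p_i,\delta)$ generate a subgroup of finite index. Fix $\ep\ll\delta$ and a lift $x$ of such a point to the universal cover.

The deck transformations moving $x$ by less than $\ep$ form a finite set $S$ which spans $\R^n$. Choose $a_1,\dots,a_n\in S$ with maximal determinant. In this basis all elements of $S$ have coordinates in $[-1,1]$, so the lattice generated by the $2a_j$ meets $S$ only in $0$. Hence the orbit of $x$ contains $c(\delta/\ep)^n$ points which are $\ep$-separated and within distance $\delta$ of $x$. Varying $x$, we find $c(\delta/\ep)^3$ such points in a ball of radius $2\delta$. So the covers have a three-dimensional limit, and (P) applies to them.
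\end{proof}

\begin{lemma}\label{ends}
Let $Y$ be a tube. If $Y=\R$, the curvature tends to zero locally uniformly. Near an endpoint, the curvature is bounded if and only if the meridian of the solid torus, measured on the fiber over a fixed interior point, has length bounded away from zero.
\end{lemma}

\begin{proof}
If $Y=\R$, the limit of the covers splits off a line and $\R^2$ acts transitively on the other factor, so it is flat. For the second statement, the choice of fiber is irrelevant by (C3). If the curvature is bounded, the Killing field which vanishes on the core has length comparable to the distance from the core, as long as this distance is small. If the meridian is long, the universal cover of the solid torus is noncollapsed, and (P) applies.
\end{proof}

A family of time slices is \emph{admissible} if no sequence in it, viewed at scale $D$, converges to a tube or to a surface without boundary.

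\begin{lemma}\label{admissible}
A sequence of slices from an admissible family never converges to a tube. If its curvature is bounded on bounded sets and $r(p_i)$ is bounded, then $\dim Y=3$.
\end{lemma}

\begin{proof}
The first statement follows from (C4). If the second fails, then $Y$ is a surface without boundary by (C3), and it is noncompact. Its asymptotic cone is the limit at scales $\lambda_i$ which tend to infinity slowly. If the cone is two-dimensional, it has no boundary, and Lemma \ref{interior} gives $r(p_i)\ge c\lambda_i$. Otherwise its fibers are circle bundles over circles, so it is a tube. Both are impossible.
\end{proof}

An embedded torus is an \emph{$L$-torus} if its intrinsic diameter is at most $L$ and, for each of its sides, it contains an essential loop of length at most $L$ which is contractible in that side. We call $(p,t)$ \emph{$(L,\rho)$-thin} if $r(p,t)\ge\rho$ and either
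\begin{itemize}
\item[(a)] $\inj(p,t)\le L$, or
\item[(b)] $p$ lies on an $L$-torus, both sides of which reach distance $\rho/2$ from $p$.
\end{itemize}
In case (a), the next two results assume that all time slices involved belong to a fixed admissible family, on which the constants depend.

\begin{lemma}\label{high}
There are $\ep,c,B>0$ with the following property. If $(p,t)$ is $(L,\rho)$-thin, $L\le\ep\rho$, and $r(p,t)\le2\rho$, then $R\ge cL^{-2}$ somewhere in $B_t(p,B\rho)$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\rho=1$, $L_i\to0$, and $R=o(L_i^{-2})$ on $B(p_i,i)$. In case (a), Lemma \ref{admissible} shows that $Y$ is a surface and that the curvature is unbounded at bounded distance. In case (b), $Y$ has a cut point, so it is a tube by (C3), and the given torus is homotopic to a fiber. Both meridians are short. By Lemma \ref{ends}, $Y$ has an endpoint, at which the curvature is unbounded.

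In both cases, point picking gives $q_i$ at bounded distance from $p_i$ such that $\lambda_i=R(q_i)^{-1/2}\to0$ and the curvature at scale $\lambda_i$ is bounded on bounded sets around $q_i$. Note that $\lambda_i\gg L_i$. We will use the gradient flow of a distance function $d(p',\cdot)$. Outside $B(p',1/4)$ its time-$s$ map is $e^{4s}$-Lipschitz, and it moves points along minimizing geodesics from $p'$ (see \cite{Pet}).

In case (a), the circle fibers in $B(p_i,3/4)$ have length $O(L_i)$ by (C3). With $p'=p_i$, the flow carries one of them to a loop at $q_i$, through loops of length $O(L_i)$. These are much shorter than the conjugate radius. So the property that the lift to the tangent space is not closed is preserved. But $\inj(q_i)\ge c\lambda_i$ by Lemma \ref{admissible}, a contradiction.

In case (b), take $p'$ at distance $1/2$ on the side opposite to $q_i$, and apply the flow to the torus. This shows that, on the side of $q_i$ and at bounded distance, the level sets of $d(p',\cdot)$ have diameter $O(L_i)$. So the limits at $q_i$ are tubes at all scales between $\lambda_i$ and $1$. At scale $\lambda_i$ the limit is not flat, so it has an endpoint, at which the curvature is bounded. The flow carries the meridian to a loop of length $O(L_i)$ over an interior point of this tube. This contradicts Lemma \ref{ends}.
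\end{proof}

\begin{proposition}\label{recede}
Suppose that $(p,t)$ is $(L,\rho)$-thin and $L/\rho$ is sufficiently small. Then for $s\ge0$ the point $(p,t-s)$ is $(2L,c(\rho+s/L))$-thin, and
\[g(t)\le g(t-s)\le(1+CL/\rho)\,g(t)\quad\text{on }B_t(p,\rho/4).\]
\end{proposition}

\begin{proof}
Let $t'=t-AL\rho$. On $B_t(p,\rho)$, lengths at time $t'$ exceed those at time $t$ by a factor of at most $e^{AL/\rho}$. If $r(p,t')\le2\rho$, then Lemma \ref{high} and \eqref{harnack} give $c/L\le C/\rho+CB/(AL)$. This is false if $A$ is large and $L/\rho$ is small. So $r(p,t')\ge2\rho$. In case (b), both sides now reach distance $\rho$, by Lemma \ref{ends} and compactness. Hence $(p,t')$ is $(Le^{AL/\rho},2\rho)$-thin. We iterate. The ratios $L/\rho$ decay geometrically, and the assertions follow.
\end{proof}

In the next two lemmas we assume that $D^2R_{\max}\to\infty$ as $t\to-\infty$. A \emph{limit} means a limit at scale $D$ as $t\to-\infty$. By Lemma \ref{interior}, each limit is an interval or a surface with boundary.

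\begin{lemma}\label{persist}
If one limit is a tube, then all limits are tubes.
\end{lemma}

\begin{proof}
Let $\beta(t)$ be the Gromov--Hausdorff distance from $(M,D^{-2}g(t))$ to $[0,1]$. While $\beta$ is small, the type of fiber does not change. So if the lemma fails, there are a small $\delta>0$ and times $t_i'<t_i\to-\infty$ such that $\beta(t_i')=\delta$, $\beta(t_i)\to0$, and the fibers are tori with $\beta\le\delta$ on $[t_i',t_i]$.

Fix $\delta'\ll\delta$, and let $t_i''$ be the first time after $t_i'$ with $\beta=\delta'$. The slices in $\bigcup_i[t_i',t_i'']$ form an admissible family. At time $t_i''$, a point $p_i$ in the middle has $r\ge cD$ by Lemma \ref{interior}, with $c$ independent of $\delta'$, and it has $\inj=o(D)$. By Proposition \ref{recede}, some ball around $p_i$ at time $t_i'$ is, after rescaling, $C\delta'$-close to an interval. But the limit at the times $t_i'$ is two-dimensional. As $\delta'\to0$ this contradicts (C4).
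\end{proof}

\begin{lemma}\label{twoends}
Suppose that all limits are tubes. Let $m_1,m_2$ be the lengths of the two meridians on the middle fiber, divided by $D$. Then $\liminf_{t\to-\infty}(m_1+m_2)=0$.
\end{lemma}

\begin{proof}
Otherwise, by Lemma \ref{ends}, at each time one end has curvature $O(D^{-2})$, and the meridian of the other end has length $o(D)$. Apply (C3) to the solid torus at the first end. Let $l$ be the length of its core, and $\vartheta\in[0,\pi]$ the rotation angle of the holonomy along the core.

On the middle fiber, the area is comparable to $lD$, and the shortest loop homotopic to the core has length comparable to $l+\vartheta D$. The other meridian is homotopic to the core, so $\vartheta\to0$. The diameter of the fiber is at least $clD/(l+\vartheta D)$, and it is $o(D)$. So $l/D=o(\vartheta)$.

Choose $t'<t$ with $D(t')=2D(t)$. By \eqref{harnack} and $D^2R_{\max}\to\infty$, we have $t-t'=o(D^2)$. So near the first end, $g(t')$ and $g(t)$ are $o(1)$-close in every $C^m$ at scale $D$. The two cores lie within distance $o(D)$ of each other. Hence $l(t')=(1+o(1))l(t)$, and the cores are joined by a homotopy of area $o(lD)$. It follows that $|\vartheta(t')-\vartheta(t)|=o(l/D)$. Summing over successive doublings and using $\vartheta\to0$, we obtain $\vartheta=o(l/D)$, a contradiction.
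\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Suppose that $D^2R_{\max}$ is bounded along some $t_i\to-\infty$. If (B) fails, the normalized metrics subconverge smoothly to a metric of positive scalar curvature. Then Perelman's $\nu$-functional is bounded below at the times $t_i$, and its monotonicity \cite{P02} gives (A).

Now let $D^2R_{\max}\to\infty$. If some limit is a tube, Lemmas \ref{persist} and \ref{twoends} provide a thin point of type (b) with $L/\rho$ small. Otherwise the slices with $-t$ large form an admissible family. Then either $\inj\ge cr$ everywhere, which gives (A), or there is a thin point of type (a) with $L/\rho$ small.

Let $p$ be the thin point. By Proposition \ref{recede}, $r(p,t)\ge c|t|$, and $g(t)$ converges on $\Omega=\bigcup_tB_t(p,c|t|)$ to a complete flat metric. In case (b), $\Omega=\R\times T^2$. In case (a), $\Omega\ne\R^3$, and its asymptotic cone is two-dimensional by Lemma \ref{admissible}. So $\Omega$ is the quotient of $\R^3$ by a screw motion whose rotational part has finite order $n$.

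In case (a), any limit at scale $D$ is a surface with boundary. By (C1), the simply connected manifold $M$ carries a circle action with short orbits and with fixed points. Such an action on $S^3$ has no exceptional orbits. Its orbits wind $n$ times around the core of $\Omega$, so $n=1$.
\end{proof}

\section{Collapse with bounded curvature and proof of Theorem \ref{typeI}}\label{s3}

Let $Z=a\partial_1+b\partial_2$ with $a,b>0$. We regard tensors which are $Z$-invariant and annihilate $Z$ as tensors on the leaf space $\Sigma$. By \cite{WZ} (see \cite{Wu} for rational $a/b$), $\Sigma$ carries a unique shrinking soliton $\bar g_Z$ with lifetime $1$. Moreover, the Ricci flow of any positively curved metric on $\Sigma$ converges to it, modulo scaling and diffeomorphisms. The soliton is $T^2$-invariant and positively curved. It is given by an explicit ODE and depends continuously on $Z$.

In coordinates $w_j=|w_j|e^{i\theta_j}$ on $\mathbb C^2$, put
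\[\eta_Z=\frac{|w_1|^2d\theta_1+|w_2|^2d\theta_2}{a|w_1|^2+b|w_2|^2},\qquad\hat g(\lambda,l)=\lambda^2\bar g_Z+l^2\eta_Z^2,\qquad\zeta=l/\lambda.\]
Let $d_L$ denote the Lipschitz distance between metrics modulo diffeomorphisms. We work in one of three settings.
\begin{itemize}
\item[(S1)] $Z$ is fixed and $a/b$ is rational.
\item[(S2)] $Z$ lies in a compact set, and the $T^2$-orbits of $\hat g(\lambda,l)$ have diameter at most $\delta\lambda$.
\item[(S3)] $Z$ is fixed, and all metrics and maps are $T^2$-equivariant.
\end{itemize}

\begin{lemma}\label{step}
There are $A\ge4$, $C$, and $\delta>0$ such that the following holds for $\zeta\le\delta$, $\ep\le\delta$, and $\tau=(1-A^{-2})\lambda^2$.
\begin{itemize}
\item[(i)] If $d_L(g(0),\hat g(\lambda,l))\le\ep$, then the Ricci flow $g(t)$ exists on $[0,\tau]$ and stays within $C(\ep+\zeta)$ of $\hat g(\sqrt{\lambda^2-t},l)$. There are $\lambda',l'$ with
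\[d_L(g(\tau),\hat g(\lambda',l'))\le\tfrac12\ep+C\zeta,\qquad|\log(A\lambda'/\lambda)|+|\log(l'/l)|\le C\ep.\]
\item[(ii)] If $g(0)$ is $\delta$-close to $\hat g(\lambda,l)$ in $C^{[1/\delta]}$ at scale $\lambda$, and a second flow satisfies $d_L(\tilde g(0),g(0))\le\ep$, then $d_L(\tilde g(\tau'),g(\tau))\le A\ep/4$ for some $\tau'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\lambda=1$, and let $\bar g(t)$ be the flow of $\bar g_Z$. The metrics $\bar g(t)+l^2\eta_Z^2$ solve the Ricci flow up to an error $O(\zeta)$. So the flow starting at $\hat g(1,l)$ stays within $C\zeta$ of $\hat g(\sqrt{1-t},l)$. We use this flow as background in (i), and $g$ as background in (ii).

In Ricci--DeTurck gauge, the difference $h$ between the other flow and the background satisfies $|\nabla^mh|\le C_m\ep t^{-m/2}$. This standard estimate (see e.g.\ \cite{BK}) comes from the maximum principle and needs no bound on the injectivity radius. For $t\le1/2$ its constants do not depend on $A$.

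Fix $A$ and let $\delta\to0$. In (S1) and (S2), each element of the circle or torus is the time-one flow of a vector field with small $C^1$-norm. So $h/\ep$ differs from its average by $o(1)$. Thus in all settings, $h/\ep$ subconverges to a $y$-independent solution $k+2\alpha\,dy+u\,dy^2$ of the Lichnerowicz heat equation on $(\Sigma\times\R,\bar g(t)+dy^2)$. It is invariant under the circle or torus, and is bounded at $t=1/2$, with its derivatives, independently of $A$.

The function $u$ and the one-form $\alpha$ solve the heat equation. There is no nonzero parallel one-form on $\Sigma$. So the strong maximum principle and self-similarity give $\operatorname{osc}u+|\alpha|\le C(1-t)^c$, while $|u|\le C$.

The trace of $k$ solves $\Box v=Rv$. Write it as $\beta R+\Delta w$ at $t=1/2$, with $\beta\in\R$, and extend $w$ by the heat equation. Then $k'=k-\beta\Ric-\nabla^2w$ is a trace-free solution of the Lichnerowicz heat equation. So $\Box|k'|\le-R|k'|$, and $|k'|\le C(1-t)^c$.

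At time $\tau$, we remove $\nabla^2w$ by a diffeomorphism. We remove $\beta\Ric$ by a shift in time, which in (i) amounts to changing $\lambda'$. In (i) we also remove the mean of $u$ by changing $l'$. What remains is at most $(CA^{-2c}+o(1))\ep$ in (i), and at most $C\ep$ in (ii), with $C$ independent of $A$. It suffices to take $A$ large.
\end{proof}

When (i) is iterated, $\zeta$ grows geometrically. So $\ep_j\le2^{-j}\ep_0+C\zeta_j$, and the changes of $\log l$ are summable. As long as $\zeta$ is small and the setting persists, we obtain
\begin{equation}\label{model}
d_L\big(g(t),\hat g(\lambda(t),l_0)\big)\le C\big(\ep_0+l_0/\lambda(t)\big).
\end{equation}

\begin{lemma}\label{entry}
Under (B), there are times $t_i\to-\infty$ and vector fields $Z_i$ in a compact set such that $d_L(g(t_i),\hat g(\lambda_i,l_i))\to0$ and $\zeta_i\to0$. If the limit in (B) is a surface, $Z_i$ can be taken fixed and rational.
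\end{lemma}

\begin{proof}
By (C3), the normalized metrics in (B) are close to metrics invariant under an action of $S^1$ or $T^2$. The action is global since $M$ is simply connected, and it is conjugate to a linear one. In the first case let $Z_i$ be its generator; this is fixed, since the base orbifold is.

In the second case, let $Z_i$ be a Killing field whose derivative vanishes on the first core. The cores are short, so $\partial_1$ and $\partial_2$ converge to nonzero proportional Killing fields. Therefore the direction of $Z_i$ stays away from the two axes.

In both cases the metrics converge, after gauge transformations, to a $y$-independent metric on $\Sigma\times\R$ with nonnegative curvature. Here $\partial_y$ is the limit of a multiple of $Z_i$, and $dy$ is the limit of a multiple of $\eta_{Z_i}$. Solve $\Delta(y+w)=0$ for a function $w$ on $\Sigma$. By Bochner's formula and the maximum principle, $d(y+w)$ is parallel.

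So the limit is locally the product of a line and a metric $\bar g$ on $\Sigma$, and $\partial_y$ is the sum of a parallel field and a Killing field $X$ of $\bar g$. As the flow of $\bar g$ becomes extinct, it approaches the soliton and $|X|\to0$. The flows of the normalized metrics converge to this product flow. A diagonal sequence of later times has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typeI}]
In setting (S3), start from $\hat g(\lambda_0,1)$ and stop when $\zeta$ reaches a fixed small value. Letting $\lambda_0\to\infty$ gives an invariant Type I ancient solution $g_Z$. It satisfies \eqref{model} with $\ep_0=0$ and $l_0=1$, and by smoothing the same estimate holds in every $C^m$.

Let $g$ have property (B). It has no three-dimensional limit at scale $D$, since it would then be $\kappa$-noncollapsed. If it has a limit which is a surface without boundary, we apply Lemma \ref{entry} to that sequence and use (S1). Otherwise all limits with bounded curvature are intervals, and we use (S2). In both cases the iteration starting at $t_i$ continues up to a time independent of $i$. Indeed, if it stopped at times tending to $-\infty$, we would obtain one of the excluded limits.

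By \eqref{model} at a fixed time, $l_i$ is bounded above and below. Passing to the limit and rescaling $Z$, we obtain \eqref{model} for $g$ with $\ep_0=0$ and $l_0=1$. So for $-t$ large there is a time $s$ with $d_L(g(s),g_Z(t))\le C/\lambda(t)$.

Now iterate Lemma \ref{step}(ii). This is allowed, since for irrational $a/b$ the setting (S2) holds once $\zeta$ is small. Each step reduces $\lambda\,d_L$ by a factor of at least $2$. Letting the starting time tend to $-\infty$, we see that arbitrarily early slices of $g_Z$ are isometric to slices of $g$. Hence the flows agree up to a translation in time.

Finally, the soliton determines $a/b$ up to inversion. The limit of $\int R$ is positive and homogeneous of degree $-1$ in $Z$, so it determines the scale of $Z$.
\end{proof}

\section{A priori estimates for solutions with a flat limit}\label{s4}

\begin{lemma}\label{decay}
Given $b,\gamma>0$, there are $\ep,a,C>0$ with the following property. Consider a flow with nonnegative curvature on a closed manifold for $t_0\le t\le t_1$. Let $\varrho(t)=\rho+b(t_1-t)$. On $\{d_t(q,\cdot)\le\varrho\}$ suppose that $R\le\ep$, $0\le f\le1$, and
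\[\Box f\le V(t)f+e^{-\gamma\varrho},\qquad0\le V\le\ep.\]
Assume either that $f\le e^{-\gamma\varrho}$ at time $t_0$, or that $t_0=-\infty$, $V$ is integrable, and $\sup f\to0$ as $t\to-\infty$. Then $f\le Ce^{-a\varrho/2}$ on $\{d_t(q,\cdot)\le\varrho/2\}$.
\end{lemma}

\begin{proof}
We have $\Box d_t\ge-C\sqrt\ep-2/d_t$ in the barrier sense \cite[8.3]{P02}. So $\Phi=e^{-a\varrho}\cosh(ad_t)$ satisfies $\Box\Phi\ge(ab-3a^2-Ca\sqrt\ep)\Phi$. Choose $a\le\gamma$ small and then $\ep$ small, and compare $f$ with $C\Phi$.
\end{proof}

A solution with flat limit $\R^k\times T^{3-k}$ is \emph{$\Lambda$-regular up to time $t_1$} if $D(t)\le\Lambda|t|$ and $r(o,t)\ge|t|/\Lambda$ for all $t\le t_1$. This always holds for some $\Lambda$ and $t_1$.

\begin{proposition}\label{regular}
For $t\le\min\{t_1,-C\}$ the following holds, with constants depending only on $\Lambda$ and $g_\infty$.
\begin{itemize}
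\item[(i)] Each ball of radius $\lambda\in[C,|t|]$ contains a point with $r\ge c\lambda$. Moreover, $R\le C$ and $\inj\ge c$.
\item[(ii)] If $r=r(q,t)\ge r_0$, then $q\in\Omega$ and $r(q,t-s)\ge c(r+s)$ for $s\ge0$. Moreover, $|\nabla^m(g(t)-g_\infty)|\le C_me^{-cr}$ at $q$.
\item[(iii)] Any two points with $r\ge r_0$ satisfy $d_{g_\infty}\le C(d_t+1)$.
\end{itemize}
\end{proposition}

\begin{proof}
The bound $R\le\Lambda^2t^{-2}$ is integrable, so $g(t)$ is close to $g_\infty$ on $\{|x|\le c|t|\}$. By volume comparison, $\mathrm{vol}\le C|t|^k$. By a theorem of Perelman \cite{P95}, the volume of a closed three-manifold with nonnegative sectional curvature is comparable to the product $w_0w_1w_2$ of its Urysohn widths. The flat region gives $w_{k-1}\ge c|t|$ and $w_2\ge c$. Hence $w_k\le C$.

Consider a sequence of slices at scales $\lambda_i\to\infty$. Its limit has dimension at most $k$, since $w_k\le C$. By (C4), it has dimension exactly $k$, and it is a tube if $k=1$. The curvature is bounded near interior points, by Lemma \ref{interior}. It is unbounded near boundary points. For $k=2$ this is (C3). For $k=1$ it follows from Lemma \ref{ends}, since the gradient flow used in Lemma \ref{high} carries the meridians at $o$ to loops of bounded length in any fiber.

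The interior of the limit is dense and convex. This proves the first part of (i), and also the following statement:
\begin{itemize}
\item[($*$)] If $\lambda\ge C(A)$, and $r\ge\lambda/A$ at two points at distance at most $\lambda$, then $r\ge c(A)\lambda$ along any minimizing geodesic between them.
\end{itemize}

Next, a point with $r\ge r_0$ is $(C,r)$-thin. For $k=1$ we have just seen this. For $k=2$ we have $\inj\le Cw_2$, and the slices form an admissible family. Indeed, a limit surface without boundary would give $R\le Ct_i^{-2}$ for all $t\le t_i$, which is incompatible with $D(t)\ge c|t|$ as $t\to-\infty$. So Proposition \ref{recede} gives $r(q,t-s)\ge c(r+s)$.

By ($*$), at a sufficiently early time $q$ is joined to $o$ by a geodesic consisting of thin points. The length of this curve stays bounded backward in time. As $g_\infty$ is complete, $q\in\Omega$. Lemma \ref{decay} with $f=R$ gives $R\le Ce^{-cr}$, and Shi's estimates complete the proof of (ii). Balls of a fixed radius now have volume at least $c$, so (P) gives the rest of (i). For (iii), go back in time by $d_t+C$ and use ($*$).
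\end{proof}

We next construct a weight which measures closeness to the curved region.

\begin{lemma}\label{weight}
There is a Lipschitz function $h(x)$ such that, for each small $a>0$, the function $\omega=\min\{1,e^{a(t-h)}\}$, extended by $1$ outside $\Omega$, has the following properties for $t\le t_2$, where $-t_2$ is large.
\begin{itemize}
\item[(i)] Where $\omega<1$, we have $r\ge r_0+c(h-t)$. Conversely, $\omega\to0$ uniformly as $r\to\infty$.
\item[(ii)] A subsolution of the heat equation which is at most $\omega$ at time $t-s$ is at most $Ce^{-cs}$ at time $t$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h_0(q)$ be the last time at which $r(q,\cdot)\ge r_0$, among the times covered by Proposition \ref{regular}. By part (ii) of that proposition, $h_0$ has bounded oscillation on unit balls of $g_\infty$. Average it over the torus factor, mollify it at a large scale, and subtract a large constant. The result $h$ has bounded gradient and small Hessian, and it satisfies the first part of (i). The second part holds because a limit flow with bounded curvature which is flat at one time stays flat.

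On $\{\omega<1\}$ the metric is close to $g_\infty$, so $\Box\omega\ge a\omega/2$ there. Thus $\omega$ is a supersolution on $M$. Each point lies within bounded distance of a unit ball in $\{\omega<1\}$, and $\log\omega$ is Lipschitz. By Duhamel's formula and bounded geometry, the heat flow of $\omega(\cdot,t-1)$ is at most $(1-c)\omega(\cdot,t)$ at time $t$. Iteration gives (ii).
\end{proof}

We always take $a$ so small that the errors $e^{-cr}$ below are $O(\omega^2)$.

\section{A comparison principle and proof of Theorem \ref{torus}}\label{s5}

Let $g_1,g_2$ be Ricci flows on closed three-manifolds, where $g_2$ has nonnegative sectional curvature. We consider the harmonic map heat flow $F_t$ from $g_1(t)$ to $g_2(\sigma(t))$, and call $\sigma$ the clock. Let $|dF|$ be the operator norm. Lipschitz initial maps are smoothed first, with an arbitrarily small loss.

Choose orthonormal frames with $dF(e_j)=\lambda_jf_j$. In Bochner's formula (cf.\ \cite{LT,LW,FLS}), the Ricci curvature of $g_1$ cancels against the motion of the frame, and we get
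\begin{equation}\label{bochner}
(\Box F^*g_2)(v,v)=-2|\nabla dF(\cdot,v)|^2+2\sum_j(\lambda_j^2-\sigma')\,\Rm_2(dFv,f_j,f_j,dFv).
\end{equation}

\begin{proposition}\label{comparison}
Let $u>0$ solve the heat equation for $g_1$, with $|dF|\le u$ initially. If $\sigma'\ge\max u^2$, then $F$ exists as long as both Ricci flows do, and $|dF|\le u$.
\end{proposition}

\begin{proof}
By \eqref{bochner} and Kato's inequality, $\Box|dF|\le C(|dF|^2-u^2)_+$ in the barrier sense. The maximum principle gives $|dF|\le u$, and this bound prevents singularities.
\end{proof}

Suppose that $g_1$ has a flat limit and that $|dF|\le1+\eta\omega_1$ at time $t_0$. By Lemma \ref{weight}, we may take $\sigma'=(1+C\eta e^{-c(t-t_0)})^2$. Then
\begin{equation}\label{cost}
|dF_t|\le1+C\eta e^{-c(t-t_0)},\qquad\int(\sigma'-1)\,dt\le C(\eta+\eta^2).
\end{equation}

\begin{lemma}\label{rigid}
Let $g_1,g_2$ be ancient solutions on $M$. Suppose there are ancient $1$-Lipschitz harmonic map heat flows of nonzero degree from $g_1(t)$ to $g_2(t+s)$ and from $g_2(t)$ to $g_1(t+s')$, with $s+s'\le0$. Then $s+s'=0$, and both are time-independent isometries.
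\end{lemma}

\begin{proof}
The maps are onto, and volume decreases strictly in time. So $s+s'=0$, the volumes agree, and all singular values equal $1$. An isometry is harmonic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
\emph{Uniqueness.} Let $g$ have flat limit $dx^2+G$. The two meridians form a basis of $\pi_1(T^2)$, and we call them $\partial_1,\partial_2$. Consider an unrescaled pointed limit as $t\to-\infty$ at the end with meridian $\partial_j$. It is a nonflat ancient solution with bounded curvature on an open solid torus. So its universal cover splits off a line, and the other factor is the cigar \cite{Chu,DS}. In the chart, this limit is therefore
\[g_\infty-\frac{E}{1+E}(dx^2+e^2),\qquad E=\exp\big(\pm2(x-x_0)/\ell+4t/\ell^2\big).\]
Here $\ell=|\partial_j|_G$, and $e$ is the unit covector dual to $\partial_j$. The only free parameter is $x_0$.

Now let $g_1,g_2$ have the same $G$. Locate each end by the value of $x$ at which its meridian has half of its limiting length. Choose $t_i,t_i'\to-\infty$ so that the two ends are equally far apart in $g_1(t_i)$ and in $g_2(t_i')$. A translation in $x$ then extends to diffeomorphisms $F_i$ with $|dF_i|\le1+o(1)\omega_1$ and $|dF_i^{-1}|\le1+o(1)\omega_2$. This follows from the convergence just described near the ends, and from Proposition \ref{regular}(ii) elsewhere.

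Apply \eqref{cost} to both maps. Comparing volumes at a fixed time shows that $t_i'-t_i$ is bounded. In the limit, Lemma \ref{rigid} shows that $g_1$ is isometric to a time translate of $g_2$.

\emph{Existence.} Close off $([-i,i]\times T^2,dx^2+G)$ with fixed invariant solid tori whose meridians are $\partial_1$ and $\partial_2$. Each is taken to be a quotient of the product of a line and a nonnegatively curved cap. Run the Ricci flow from this metric, starting at a time $t_0$. It has nonnegative curvature, it shrinks to a point \cite{Ha82}, and $|\partial_j|\le L$ for a fixed $L$.

Along a normal geodesic from a core, the corresponding $\partial_j$ is a Jacobi field $J$ with $J(0)=0$, $|J'(0)|=1$, and $|J''|\le L\,\Ric(\partial_s,\partial_s)$. If the geodesic is longer than $2L$, then $|J|\le L$ forces $\int\Ric(\partial_s,\partial_s)\ge1/(2L)$.

Fix $\rho$ large. Let $t=0$ be the time at which the cores have distance $2\rho$, and let $o$ be a midpoint at that time. Then $o$ has distance at least $2\varrho(t):=\rho+|t|/(2L)$ from both cores. By the Riccati equation, the principal curvatures of an orbit are bounded by the inverse distance to the cores. So (P), applied to the universal cover of the complement of the cores, gives
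\[R\le C\varrho^{-2}+C(t-t_0)^{-1}\quad\text{on }B_t(o,\varrho).\]

For bounded $t-t_0$, the flows converge near the ends to the immortal flows of the capped cylinders. So $t_0\to-\infty$, and $R\to0$ on $B_t(o,\varrho)$ for such times. Thus $R$ is small on $B_t(o,\varrho)$ throughout, and Lemma \ref{decay} gives $R\le Ce^{-c\varrho}$ on $B_t(o,\varrho/2)$.

By (P), the Harnack inequality, and compactness, the flows subconverge to an invariant ancient solution with flat limit $dx^2+G$. Its ends approach the models above, so every principal orbit recedes from the cores and belongs to the chart. Finally, the flat limit and the meridians are determined by the flow, which gives the uniqueness of $G$.
\end{proof}

\section{Rotational symmetry of pancakes}\label{s6}

We first show that the maps of Section \ref{s5} hardly move in flat regions.

\begin{lemma}\label{still}
Let $F$ be a harmonic map heat flow between nonnegatively curved Ricci flows for $t_0\le t\le t_1$, with $|dF|\le A$ and $1\le\sigma'\le A^2$. Let $\varrho=\rho+b(t_1-t)$ with $\rho$ large. Suppose that $|\Rm|+|\nabla\Rm|\le e^{-\gamma\varrho}$ on $B_t(q_1,\varrho)$ and on $B_{\sigma(t)}(q_2,\varrho)$. Assume either that $d(F(q_1),q_2)+|\nabla dF|\le e^{-\gamma\varrho}$ on the first ball at time $t_0$, or that $t_0=-\infty$ and $d(F_t(q_1),q_2)\to0$. Then
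\[|\partial_tF|+|\nabla dF|\le Ce^{-c\varrho}\quad\text{on }B_t(q_1,\varrho/8A).\]
\end{lemma}

\begin{proof}
As long as $d(F_t(q_1),q_2)\le1$, the ball of radius $\varrho/2A$ is mapped into the second ball. There $f=|\nabla dF|$ satisfies $\Box f\le Ce^{-\gamma\varrho}(f+1)$. On the ball of half this radius, interior estimates show that $f$ is bounded, and that $f\to0$ as $t\to-\infty$ in the ancient case. Lemma \ref{decay} gives the assertion on this time interval. Integrating $\partial_tF$ shows that $d(F_t(q_1),q_2)$ never reaches $1$.
\end{proof}

\begin{definition}
Let $g_1,g_2$ be pancakes. A \emph{contraction of shift $s$} is an ancient harmonic map heat flow from $g_1(t)$ to $g_2(t+s)$ which has nonzero degree, satisfies $|dF|\le1$, and converges to the identity locally uniformly in the charts as $t\to-\infty$.
\end{definition}

Suppose that $\rho=\min\{r_1(q,t),r_2(q,t+s)\}$ is large at a point $q$ of the chart. By Lemma \ref{still} and Proposition \ref{regular},
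\begin{equation}\label{near}
F_t\text{ is }Ce^{-c\rho}\text{-close to the identity in }C^2\text{ near }q.
\end{equation}
The constants do not depend on $F$. In particular, the set of shifts of contractions is closed.

\begin{lemma}\label{produce}
Let $t_i\to-\infty$, and let $F_i$ be maps of nonzero degree from $g_1(t_i)$ to $g_2(t_i+s)$ with $|dF_i|\le1+\eta\omega_1$. Suppose that they are $e^{-c|t_i|}$-close to the identity in $C^2$ on $\{|x|\le c|t_i|\}$. Then there is a contraction of shift at most $s+C(\eta+\eta^2)$, where $C$ depends only on $g_1$ and $\omega_1$.
\end{lemma}

\begin{proof}
Evolve the $F_i$ as in \eqref{cost} and take a limit. Lemma \ref{still}, with $\varrho=c|t|$, shows that the limit converges to the identity as $t\to-\infty$.
\end{proof}

\begin{proposition}\label{slide}
Suppose that $h_1-h_2$ is bounded, and that $s$ is the least shift of a contraction from $g_1$ to $g_2$. Then there are $t_i\to-\infty$ and $x_i\in\R^2$, with $h_1(x_i)-t_i$ bounded, such that for all $t\le0$
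\[g_1(t_i+t)-g_2(t_i+t+s)\to0\]
in $C^\infty_{loc}$ in the charts centered at $x_i$.
\end{proposition}

\begin{proof}
Let $F$ have shift $s$, and fix $\eta>0$ small. Suppose that for some small $\delta>0$ and all large $-t$,
\begin{equation}\label{slack}
F_t^*g_2(t+s-\delta)\le(1+\eta\delta\omega_1)^2g_1(t).
\end{equation}
Then Lemma \ref{produce} gives a shift of at most $s-\delta+2C\eta\delta<s$. So \eqref{slack} fails for some $\delta_i\to0$ and $t_i\to-\infty$, at unit vectors $v_i$ based at points $q_i$.

By \eqref{near} and the bound for $h_1-h_2$, we have $R_2\circ F\le C\omega_1^2$. It follows that $\omega_1(q_i,t_i)\ge c$, that $|dFv_i|\to1$, and that $\Ric_2(dFv_i,dFv_i)\ge c$. Pass to pointed limits of both flows and of $F$.

In the limit, $\alpha=g_1-F^*g_2\ge0$ has a null vector $v$ at time $0$ with $\Ric_2(dFv,dFv)>0$. By \eqref{bochner}, $\Box\alpha\ge0$. So both terms in \eqref{bochner} vanish on null vectors. The second term shows that the kernel of $\alpha$ has dimension at least $2$ at this point. By the strong maximum principle \cite{Ha86}, this holds everywhere for $t\le0$.

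Suppose that $\alpha\not\equiv0$ for $t\le0$. Then at some time its kernel is a parallel plane field, and the universal cover splits. The first term in \eqref{bochner} shows that $\operatorname{tr}\alpha$ is a positive constant on each leaf. The curvature radius is constant along the line factor, and it is unbounded by Proposition \ref{regular}(i). So it is unbounded on each leaf, which contradicts \eqref{near}.

Hence the limit of $F$ is a local isometry for $t\le0$, and it does not depend on $t$. Letting $t\to-\infty$ in \eqref{near}, we see that it is the identity in the charts. We take for $x_i$ a point with $\omega_1=1/2$ at bounded distance from $q_i$.
\end{proof}

\begin{corollary}\label{extend}
Let $\psi$ be a rotation or reflection of the variable $\theta$. Let $g'$ be the pancake $g$ with its chart composed with $\psi$. If there are contractions from $g$ to $g'$ and from $g'$ to $g$, then $\psi$ extends to an isometry of the flow.
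\end{corollary}

\begin{proof}
Suppose that the infimum $s$ of the shifts in one direction is positive. In the limit of Proposition \ref{slide}, the maximum of $R$ on the circle over $x_i$ is then $s$-periodic in time. But it is positive, and tends to $0$ as $t\to-\infty$. So there are nonpositive shifts in both directions, and Lemma \ref{rigid} applies.
\end{proof}

\begin{proposition}\label{circle}
On a pancake, $\partial_\theta$ extends to a Killing field. Its zero set is $\Gamma=M\setminus\Omega$, a closed geodesic. If $e=\partial_\theta/|\partial_\theta|$, then $\Ric(e,e)\ge c(A,\Lambda)$ wherever $r\le A$ and $t\le\min\{t_1,-C(A,\Lambda)\}$.
\end{proposition}

\begin{proof}
Let $\chi$ be a cutoff function which vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. The flow of $\chi(h-t)\partial_\theta$ gives maps as in Lemma \ref{produce}, with $\eta=C$. By Corollary \ref{extend}, all rotations extend. The resulting Killing field $Z$ is uniformly bounded, by Proposition \ref{regular}(i).

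If the Ricci bound fails, we obtain a nonflat limit flow with $\Ric(e,e)=0$ at a point. Its universal cover is $\Sigma\times\R$, with $e$ tangent to the line, and $Z=X+b\partial_y$ with $X$ a Killing field of $\Sigma$. If $Z$ vanished at the point, then $e$ would lie in the image of $\nabla Z$, which is tangent to $\Sigma$. So $b\ne0$, and the time-$2\pi$ map of $Z$ is a deck transformation which translates the line.

The limit has at least quadratic volume growth, by Proposition \ref{regular}. So $\Sigma\times\R$ has Euclidean volume growth, and it is flat by (P). This contradiction proves the bound.

A point outside $\Omega$ has $r<r_0$ at all early times. If $Z\ne0$ there, then $|Z|$ would grow exponentially backward in time. So $M\setminus\Omega$ is the fixed set, and it is a single circle because $\Omega$ has one end.
\end{proof}

\begin{lemma}\label{start}
If $g_1,g_2$ are pancakes and $h_1-h_2$ is bounded, there is a contraction from $g_1$ to $g_2$.
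\end{lemma}

\begin{proof}
Let $-t$ be large. By Proposition \ref{regular}(iii), the coordinate $x$ on $\{\omega_1\le1/2\}$ extends to a $C$-Lipschitz map $X:(M,g_1(t))\to\R^2$. Outside this set, $h_1\circ X\le t+C_1$.

Fix $\ep$ small. By Proposition \ref{circle} there is an $s$, independent of $t$, such that the circles over $\{h_1\le t+C_1+1\}$ have length at most $\ep$ in $g_2(t+s)$. Their centers of mass are fixed points, so these circles lie within distance $\ep$ of $\Gamma_2$. Let $\pi$ be an equivariant $C$-Lipschitz map which collapses the $\ep$-neighborhood of $\Gamma_2$ onto $\Gamma_2$ and is the identity outside the $2\ep$-neighborhood.

Put $F=\pi(X,\theta)$. This map does not depend on its second argument where $\omega_1\ge1/2$, so it extends across $\Gamma_1$. Since $g_2\le g_\infty$, we have $|dF|\le1+C\omega_1$. The point $o$ has a single preimage, near which $F$ is the identity. So the degree is $\pm1$, and Lemma \ref{produce} applies.
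\end{proof}

By Lemma \ref{start} and Corollary \ref{extend}, the reflections of $\theta$ are isometries too. Hence $g=\bar g+\varphi^2d\theta^2$. The base is a disk with positive curvature and geodesic boundary $\Gamma$. The function $\varphi<1$ is concave, with $\varphi=0$ and $|\nabla\varphi|=1$ on $\Gamma$.

\section{A priori estimates for the warping function}\label{s7}

In this section and the next, we consider a pancake which is $\Lambda$-regular up to time $t_1$, and times $t\le\min\{t_1,-C\}$. The constants in the statements depend only on $\Lambda$ and on the parameter $A$ where it appears. Put
\[z=\operatorname{artanh}\varphi,\qquad d=d_t(\cdot,\Gamma).\]
On the product of the cigar and a line, $z=d$.

By concavity, $\varphi$ varies by a bounded factor on $B(q,d(q)/2)$. The base has area at least $cD^2$. So the universal cover of $M\setminus\Gamma$ is noncollapsed at scale $d$. For any nonnegatively curved flow of this form starting at a time $t_0\ge-\infty$, (P) therefore gives
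\begin{equation}\label{cover}
R\le Cd^{-2}+C(t-t_0)^{-1}.
\end{equation}
For a pancake, this yields $d\le Cr$. Also $r\le C(z+1)$, by Proposition \ref{regular}(ii).

\begin{proposition}\label{modica}
We have $|\nabla z|\le1$, and all derivatives of $z$ of positive order, on the base and in time, are bounded. Moreover, $z_t\le-c$ where $z\ge1$, and $|\nabla z|\ge c$ where $z\le c|t|$.
\end{proposition}

\begin{proof}
The function $w=-\log\varphi$ solves $\Box w=0$ on $\Omega$. Equivalently,
\begin{equation}\label{zeq}
\Box z=-2\coth(2z)\,|\nabla z|^2.
\end{equation}
The Hessian of $w$ is nonnegative on the base, and $\nabla^2w(e,e)=-|\nabla w|^2$. So $\Box|\nabla w|\le-|\nabla w|^3$, and $P=|\nabla w|-2\sinh w$ satisfies $\Box P\le-|\nabla w|^2P$. We have $P\le\varphi$, since $|\nabla\varphi|\le1$, and also $P\le C\omega$. Thus $P_+$ is an ancient subsolution on $M$, and it vanishes by Lemma \ref{weight}(ii). This says that $|\nabla z|\le1$. The higher derivative bounds follow from \eqref{zeq} where $z\ge1$, and from the curvature bounds elsewhere.

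Next, $w_t=\Ric(e,e)$ satisfies
\[\Box w_t=2\langle\Ric,\nabla^2w\rangle\ge-2|\nabla w|^2w_t,\]
while $\sinh(\sqrt2w)$ satisfies the corresponding equation. By Proposition \ref{circle}, $w_t>c\sinh(\sqrt2w)$ on $\{z=1\}$. Lemma \ref{weight}(ii) extends this inequality, in weak form, to $\{z\ge1\}$. This gives $z_t\le-c$.

Where $z$ is bounded, there is a point at bounded distance where $z$ is larger by $1$. So concavity of $\varphi$ gives $|\nabla z|\ge c$. Suppose now that $|\nabla z|(q_i)\to0$, with $z(q_i)\to\infty$ and $z(q_i)\le c|t_i|$. Then $w/w(q_i)$ converges to a positive convex function on $\R^2$ with $\Delta w\ge cw$ and a minimum at the origin. The convex sets $\{z\ge z(q_i)\}$ have area at least $cD^2$. By volume comparison, the limit function attains its minimum on a set of positive area. This contradicts $\Delta w>0$.
\end{proof}

In particular, $z$, $d$, and $r$ are comparable when they are large. Let $H\ge0$ be the geodesic curvature of the level curves $\gamma_b=\{z=b\}$ in the base. Let $n=\nabla z/|\nabla z|$ and $\delta=-\log|\nabla z|\ge0$. Bochner's formula gives
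\[\Box\log|\nabla w|=(\partial_n\log|\nabla w|)^2-H^2-|\nabla w|^2.\]
Using $|\nabla w|=2|\nabla z|/\sinh2z$ and \eqref{zeq}, we obtain
\begin{equation}\label{defect}
\mathcal L\delta:=\Box\delta+4\coth(2z)\langle\nabla z,\nabla\delta\rangle=H^2-(\partial_n\delta)^2.
\end{equation}

Fix a point $x$ of the base at which $\rho=d_t(x,\Gamma)$ is large. Put $\beta=1/100$ and $W=\rho^\beta$. Let $f=d_t(x,\cdot)$ on the base, and $\rho_b=\min_{\gamma_b}f$. For $b\le AW$, Proposition \ref{modica} gives $\rho-CW\le\rho_b\le\rho$.

At a point of $\gamma_b$, let $\vartheta$ be the angle between $n$ and a minimizing geodesic to $x$. The distance to $\gamma_b$ is concave on the convex set $\{z\ge b\}$. Hence
\begin{equation}\label{angle}
\cos\vartheta\ge\rho_b/f.
\end{equation}

\begin{proposition}\label{arc}
Let $b\le AW$. Let $\alpha\subset\gamma_b$ be an arc of length $\ell=\rho^{1/4}$ which contains a point with $f\le\rho_b+20\log\rho$. Then $f$ varies by $o(1)$ on $\alpha$, and $\int_\alpha\delta\le C\rho^{-11/10}\ell$.
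\end{proposition}

\begin{proof}
\emph{Step 1: an integral bound for $H$.} Consider any level $b'\le CW$. On $\gamma_{b'}\cap\{f\le\rho+CW\}$, \eqref{angle} gives $|f'|\le C(W/\rho)^{1/2}$, where the prime denotes the arclength derivative. This proves the first assertion.

Let $B$ be a ball of radius $3\ell$ centered on $\alpha$. Integrate $\Delta_{\bar g}f\le1/f$ against a cutoff function over $\{z\ge b'\}$, and use \eqref{angle}. This shows that $\gamma_{b'}\cap2B$ has length at most $C\ell$.

Along $\gamma_{b'}$ we have $f''\le1/f-H\cos\vartheta$ in the sense of distributions. Test this with the product of a cutoff function for $B$ and a cutoff function in $(f-\rho)/W$. We find
\[\int_{\gamma_{b'}\cap B\cap\{f\le\rho+CW\}}H\le\frac{C\ell}{\rho}+C\sup|f'|+\frac{C\ell}{W}\sup|f'|^2\le C(W/\rho)^{1/2}.\]
The same holds at all times in $[t-CW,t]$, since distances and $z$ change by $O(W)$. Let $\mathcal N$ be the set of points within distance $CW$ of $\alpha$ during these times. The coarea formula gives $\iint_{\mathcal N}H\le CW^{5/2}\rho^{-1/2}$.

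Cover $\mathcal N$ by unit cells in space-time with bounded overlap. The function $H$ has bounded derivatives. So, by interpolation, for every $\eta>0$
\beg{equation}\label{cells}
\sum_{\text{cells}}\sup H^2\le C(\eta)\,(W^{5/2}\rho^{-1/2})^{2-\eta}.
\end{equation}

\emph{Step 2: a barrier for $\delta$.} Let $q\in\alpha$, and let $Q=\{d_{t'}(q,\cdot)\le N,\ t-N\le t'\le t\}$, where $N$ is a large multiple of $W$. On $Q$ we have $\delta\le C$, and $\delta=0$ on $\Gamma$. Moreover, $\mathcal Lz\ge c$ and $\mathcal Le^z\ge c\coth(2z)e^z$. So for small $a>0$, the function
\[\Phi=e^{z-aN}\big(\cosh(a\,d_{t'}(q,\cdot))+e^{a(t-t')}\big)\]
satisfies $\mathcal L\Phi\ge0$. By \eqref{defect}, $\delta\le Cz\sup_QH^2+C\Phi$ on $Q$. In particular,
\[\delta(q,t)\le CW\sup_QH^2+e^{-W}.\]

Each cell meets $Q$ only for $q$ in a subset of $\alpha$ of length $O(W)$, by the length bound of Step 1 at radius $CW$. So \eqref{cells} gives
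\[\int_\alpha\delta\le CW^2(W^{5/2}\rho^{-1/2})^{2-\eta}\le C\rho^{-0.92}\]
for small $\eta$. Since $0.92+0.25>1.1$, the proposition follows.
\end{proof}

\section{The measure at infinity and uniqueness of pancakes}\label{s8}

Let $\K(y)=\pi^{-1}K_0(|y-x|)$. This function solves $\Delta\K=\K$ away from $x$, and is asymptotic to a multiple of $|y-x|^{-1/2}e^{-|y-x|}$. In this section, integrals and derivatives refer to the flat metric of the chart. Define
\[\Theta(x,t,b)=e^{-b}\int_{\{z\le b\}}\K\,dy,\qquad J(b)=e^{-b}\int_{\gamma_b}\frac{\K}{|\nabla z|}.\]

\begin{proposition}\label{measure}
There is a positive solution $U$ of $\Delta U=U$ on $\R^2$ with the following property. If $\rho=d_t(x,\Gamma)$ is large and $A^{-1}\le b/\rho^\beta\le A$, then
\begin{equation}\label{density}
|\log\Theta(x,t,b)-2t-\log U(x)|\le C\rho^{-\beta/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $b$ be comparable to $W$. On the convex set $\{z\ge b\}$, the metric agrees with the flat one up to $O(e^{-cW})$, which is negligible. The part of $\gamma_b$ where $f\ge\rho_b+20\log\rho$ contributes a fraction $O(\rho^{-10})$ of $J$. On the rest we use \eqref{angle} and Proposition \ref{arc}. With $\ep=\rho^{-1}\log\rho$, we obtain
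\begin{equation}\label{errors}
e^{-b}\int_{\gamma_b}\K\,\big|1-|\nabla z|\big|\le C\rho^{-11/10}J,\qquad e^{-b}\int_{\gamma_b}\K\,(1-\cos\vartheta)\le C\ep J.
\end{equation}

If $\nu$ is the radial unit field from $x$, then $\operatorname{div}(\K\nu)=-(1+O(\rho^{-1}))\K$ on $\{z\le b\}$. So the divergence theorem and \eqref{errors} give $\Theta=(1+O(\ep))J$. Since $\partial_b\Theta=J-\Theta$, we conclude that
\begin{equation}\label{levels}
J(b')=(1+O(\ep W))\,\Theta(x,t,b)\quad\text{for all }b,b'\text{ comparable to }W.
\end{equation}

Fix a number $W_0$ comparable to $W$. Let $\chi\ge0$ be a bump function on $[W_0,2W_0]$ with integral $1$ and $|\chi^{(m)}|\le CW_0^{-1-m}$. Put
\[I(t)=\int\K\,e^{-z}\chi(z)\,dy=\int J\chi\,db.\]
On the support of $\chi$, \eqref{zeq} reads $z_t=\Delta z-2|\nabla z|^2+O(e^{-cW})$. Up to negligible terms, this gives
\[\partial_t(e^{-z}\chi)=\Delta(e^{-z}\chi)+e^{-z}(\chi-\chi'')|\nabla z|^2.\]
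Using $\Delta\K=\K$ and \eqref{errors}, we find
\[I'=2I-\int J\chi''\,db+O(\rho^{-11/10})I.\]
By \eqref{levels} and $\int\chi''=0$, the middle term is $O(\ep/W)I$. Therefore
\[|(\log I)'-2|\le C\rho^{-1-\beta/2}.\]

At time $t-s$, the distance from $x$ to $\Gamma$ is comparable to $\rho+s$. Apply the last inequality on each dyadic range of $\rho+s$, and use \eqref{levels} to change $W_0$ from one range to the next. The errors are summable. So $e^{-2t}\Theta$ converges to a positive limit $U$, and \eqref{density} holds. For $b=|t|^\beta$, the convergence is locally uniform in $x$, and $\Delta_x\Theta=\Theta$. So $\Delta U=U$.
\end{proof}

Every nonnegative solution of $\Delta U=U$ on $\R^2$ equals $\int e^{x\cdot\xi}d\mu(\xi)$ for a unique finite nonnegative measure $\mu$ on the unit circle \cite{CL}. This defines the measure in Theorem \ref{pancake}.

Since $\log\Theta=-\rho+O(\rho^\beta)$, we have
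\begin{equation}\label{position}
|d_t(x,\Gamma)+2t+\log U(x)|\le C\,d_t(x,\Gamma)^\beta
\end{equation}
whenever $d_t(x,\Gamma)$ is large. By Proposition \ref{regular}(iii), $h(x)\le-c|x|$ for large $|x|$. Applying \eqref{position} at the time $h(x)-C$, we see that
\begin{equation}\label{hU}
h+\tfrac12\log U\quad\text{is bounded.}
\end{equation}
In particular $U$ is proper. Equivalently, the support of $\mu$ lies in no closed half-circle.

\begin{proposition}\label{injective}
Two pancakes with the same measure coincide.
\end{proposition}

\begin{proof}
By \eqref{hU} and Lemma \ref{start}, there are contractions in both directions. Suppose that the infimum $s$ of the shifts in one direction is positive, and take $x_i,t_i$ from Proposition \ref{slide}. For a fixed large $S$ and $b=S^\beta$, we have
\[\Theta_1(x_i,t_i-S,b)\big/\Theta_2(x_i,t_i-S+s,b)\to1.\]
By \eqref{density}, $2s\le CS^{-\beta/2}$. This is false for large $S$. So Lemma \ref{rigid} applies, and the resulting isometry is the identity in the charts.
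\end{proof}

\begin{lemma}\label{order}
If there is an $S^1$-equivariant contraction of shift $0$ from $g_1$ to $g_2$, then $\mu_1\le\mu_2$.
\end{lemma}

\begin{proof}
Equivariance gives $z_2\circ F\le z_1$. By \eqref{near} and continuity in time, $z_2\le z_1+Ce^{-cz_2}$ wherever $z_2$ is large. So for $b=|t|^\beta$ we have $\{z_1\le b-o(1)\}\subset\{z_2\le b\}$. Hence $U_1\le U_2$, and $U_2-U_1$ is represented by a nonnegative measure.
\end{proof}

\section{Existence of pancakes and proof of Theorem \ref{pancake}}\label{s9}

By \cite[Theorem 1.1]{BBLL}, there is a collapsed $O(2)\times O(2)$-invariant ancient solution $g^\circ$ which has the product of the cigar and a line as a pointed backward limit. By Theorem \ref{typeI} and the description of the ends in Section \ref{s5}, it has neither property (B) nor (C). So, after rescaling, it is a pancake.

By symmetry, we may normalize its measure to be $d\xi$. The translates $g^{v,s}(x,t)=g^\circ(x-v,t-s)$ have measures $e^{-v\cdot\xi-2s}d\xi$. We use them as barriers.

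Write $g^\circ=du^2+\psi^2d\phi^2+\varphi^2d\theta^2$, where $0\le u\le\rho(t)$ and $d=\rho-u$. By symmetry, the estimate in Proposition \ref{arc} holds pointwise. Moreover, $0\le\psi_u\le1$, and $1-\psi_u\le Cue^{-cd}$ by the decay of curvature. Hence
\begin{equation}\label{round}
\frac{\varphi}{\tanh d}=1+O(|t|^{-11/10}),\qquad1\le\frac u\psi\le1+C\min\Big\{\frac{\log|t|}{|t|},e^{-cd}\Big\}.
\end{equation}
By \eqref{density} at $x=0$, the quantity $\sqrt\rho\,e^{-\rho-2t}$ has a positive limit. So $\rho(t-s)-\rho(t)\to2s$.

\begin{proposition}\label{smooth}
For each smooth function $f$ on the circle, there is a pancake with measure $e^{-f}d\xi$.
\end{proposition}

\begin{proof}
\emph{Step 1: initial data.} Let $t_i\to-\infty$. Modify the profile $\tanh d$ by $O(e^{-c|t_i|})$ in the range $d\ge|t_i|/2$, so that it stays concave and is constant for $d\ge|t_i|$. Realize the resulting surface as a convex surface of revolution $\{|w|=\Phi_i(y)\}$ in $[0,\infty)\times\mathbb C$. For a convex body $K\subset\R^2$, let $P(K)$ be the boundary of the convex body
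\[\{(x,w)\in K\times\mathbb C:\ |w|\le\Phi_i(\operatorname{dist}(x,\partial K))\}.\]
If $K\supset K'$, nearest point projection is an equivariant $1$-Lipschitz map $P(K)\to P(K')$ of degree one.

Let $a_i$ be the radius of the disk $B$ for which the base of $P(B)$ has radius $\rho(t_i)$. Let $K_i$ have support function $a_i+f$. Let $g_i(t)$ be the Ricci flow starting from $P(K_i)$ at time $t_i$. It is a warped product with nonnegative curvature.

\emph{Step 2: barriers.} Let $B'$ be the disk with support function $a_i+v\cdot\xi+2s$. We identify $P(B')$ with $g^{v,s}(t_i+o(1))$ in polar coordinates. On $P(B')$, the coefficient corresponding to $\psi$ lies between $u-Ce^{-4d}$ and $u$, and it equals $u$ for $d\ge|t_i|$.

By \eqref{round}, the identification into $P(B')$ has Lipschitz constant at most
\[1+C|t_i|^{-11/10}+o(1)\omega,\]
and its inverse has Lipschitz constant at most
\[1+C|t_i|^{-11/10}+C|t_i|^{-1}e^{-d}.\]

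If $v\cdot\xi+2s\ge f$, we compose the first map with the projection to $P(K_i)$. By Proposition \ref{comparison} and Lemma \ref{weight}, we get maps $g^{v,s}\to g_i$ with Lipschitz constant $1+o(1)$ and clock $t+o(1)$.

If $v\cdot\xi+2s\le f$, we get such maps $g_i\to g^{v,s}$ from the second estimate, as follows. For bounded $t-t_i$, the flows $g_i$ converge to the cigar times a line near $\Gamma$, and to flat flows elsewhere. On the cigar, $\Box\operatorname{sech}d\ge\operatorname{sech}d$. So the heat flow of $e^{-d}$ is at most $Ce^{-S}+o(1)$ from time $t_i+S$ on. The total excess of the clock is therefore at most $CS/|t_i|+Ce^{-S}+o(1)$ for each $S$.

\emph{Step 3: the limit.} Use barriers of both kinds with $v=0$. The inner barrier bounds the volume of $g_i$ from below, so $g_i$ exists up to a fixed time. Up to that time, $D\le C|t|$ and the base has area at least $ct^2$.

Let $o$ lie over the origin. We claim that $d_t(o,\Gamma)\ge|t|$ for $t\le-C$. As long as this holds, $R$ is small on $B_t(o,|t|/2)$. This follows from \eqref{cover} when $t-t_i$ is large, and from the convergence in Step 2 otherwise. So Lemma \ref{decay} gives $R\le Ce^{-c|t|}$ on $B_t(o,|t|/4)$. The derivatives of curvature obey the same bound on a smaller ball, where the initial metric is flat. By Lemma \ref{still}, the map to the inner barrier sends $o$ to within distance $1$ of the center. It maps $\Gamma$ to $\Gamma$, so $d_t(o,\Gamma)\ge\frac32|t|$. This proves the claim.

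By (P), the flows subconverge to a pancake $g$, whose chart is the limit of the flat central parts of $P(K_i)$. By Lemma \ref{still}, the maps of Step 2 subconverge to equivariant contractions of shift $0$. Lemma \ref{order} now gives $\mu\le e^{-v\cdot\xi-2s}d\xi$ whenever $v\cdot\xi+2s\le f$, and the reverse inequality whenever $v\cdot\xi+2s\ge f$. A smooth function on the circle is touched at every point, from above and from below, by functions $v\cdot\xi+2s$. Hence $\mu=e^{-f}d\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pancake}]
In view of Sections \ref{s6} and \ref{s8}, it remains to realize a given $\mu$ whose support lies in no closed half-circle. Choose measures $\mu_j$ with smooth positive densities which converge weakly to $\mu$. Let $g_j$ be the corresponding pancakes. For some $A\ge1$ and all large $j$,
\[A^{-1}e^{|x|/A}\le U_j(x)\le Ae^{|x|}.\]

Suppose that $g_j$ is $\Lambda$-regular up to a time $t\le-C(\Lambda,A)$. By \eqref{position}, $d_t(o,\Gamma)\ge\frac32|t|$. The exponential decay of curvature then gives $r(o,t)\ge|t|$. Again by \eqref{position}, points far from $\Gamma$ satisfy $|x|\le2A|t|+C$. Every point lies within bounded distance of such a point, so $D(t)\le5A|t|$.

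Each $g_j$ is regular with some constant, so these improved bounds hold for $-t$ large. By continuity, with $\Lambda=10A$, they hold up to a time independent of $j$. By Proposition \ref{regular}, the flows and their charts subconverge to a pancake. The estimate \eqref{density} is uniform in $j$, so the function $U$ of the limit is $\lim U_j$. Its measure is therefore $\mu$. This proves Theorem \ref{pancake}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
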